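\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}_{\alpha}}
\newcommand{\W}{\mathcal{W}_{\alpha}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Uniqueness of flying wings]{Uniqueness of flying wings and steady Ricci solitons in dimension three}
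\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a three-dimensional flying wing is determined, up to scaling, by the angle of its asymptotic cone. Together with work of Brendle and Lai, this completes the classification of three-dimensional steady gradient Ricci solitons. The proof is dynamical. We first show that if a metric on $\R^3$ can be joined to a positively curved steady soliton by a nonnegatively curved path of finite $L^1$-length, then its Ricci flow is immortal and converges to that soliton. No smallness or symmetry is needed, and the Bryant soliton is included. We then determine the asymptotics of flying wings to all polynomial orders and use them to join any two wings with the same angle by almost nonnegatively curved paths of bounded length.
\end{abstract}
\maketitle
{\small\noindent\textbf{\textit{Keywords---}} Ricci flow; Steady solitons; Flying wings; Bryant soliton.}

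\section{Introduction}
A complete Riemannian manifold $(M,g)$ is a \emph{steady gradient soliton} if
\[
\Ric_g=\nabla^2f
\]
for some function $f$. The Ricci flow $\partial_tg=-2\Ric$ moves such a metric by diffeomorphisms. Steady solitons model Type-II behaviour: Hamilton \cite{eternal} proved that a simply connected eternal solution with bounded positive curvature operator, whose scalar curvature attains its space-time maximum, is a steady gradient soliton.

In \cite{DG} Di Giovanni showed that the fate of a rotationally symmetric Ricci flow on $\R^{n+1}$ without minimal hyperspheres is decided at spatial infinity. A cylindrical end produces a Type-II singularity modelled on the Bryant soliton \cite{bryant}, while decaying curvature produces an immortal solution. The limit is identified there through Hamilton's theorem and the classification of conformally flat steady solitons \cite{caochen}. Two questions arise. Which solitons can occur when the symmetry is dropped? And does the geometry at infinity also select a limit for the immortal solutions? We answer the first question completely in dimension three, by means of a result on the second.

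A three-dimensional steady gradient soliton has nonnegative sectional curvature \cite{chen}. Unless the curvature is positive, the soliton is flat or a quotient of $\R\times\text{Cigar}$. Brendle \cite{brendle} proved that the Bryant soliton is the only non-flat $\kappa$-noncollapsed example. Hamilton had conjectured that there are also \emph{flying wings}, that is, positively curved steady solitons whose asymptotic cone is a planar sector of angle $\alpha\in(0,\pi)$. Lai constructed them \cite{lai1} and showed that every angle occurs \cite{lai3}. She also proved that every positively curved steady soliton in dimension three is the Bryant soliton or an $O(2)$-symmetric flying wing \cite{lai2}. What remained was to decide how many wings have a given angle. To our knowledge this was not known for any value of $\alpha$. For the analogous translators of mean curvature flow, uniqueness is due to Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}.

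\begin{theorem}\label{thm:unique}
Two three-dimensional flying wings asymptotic to sectors of the same angle are isometric up to scaling.
\end{theorem}

We write $\W$ for the wing of angle $\alpha$, scaled so that its scalar curvature tends to $4$ along its edges.

\begin{corollary}[Classification]\label{cor:class}
Up to scaling, a complete three-dimensional steady gradient Ricci soliton is flat, a quotient of $\R\times\mathrm{Cigar}$, the Bryant soliton, or $\W$ for exactly one $\alpha\in(0,\pi)$. In particular, every flying wing is $\mathbb Z_2\times O(2)$-symmetric.
\end{corollary}

Thus the eternal solutions in Hamilton's theorem form, in dimension three, a single one-parameter family up to scaling.

We obtain Theorem \ref{thm:unique} by showing that a wing attracts a large class of flows. A complete metric has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor has bounded derivatives of every order. We let $\Lip(g,\bar g)$ be the infimum of all $\lambda$ such that $e^{-\lambda}\bar g\le\Psi^*g\le e^{\lambda}\bar g$ for some diffeomorphism $\Psi$. An immortal solution \emph{converges to} $\bar g$ if $\Lip(g(t),\bar g)\to0$ as $t\to\infty$. No rescaling is involved.

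Consider $O(2)$-symmetric metrics on $\R^3$ of the form
\begin{equation}\label{eq:warped}
g=\sigma+\phi^2\,d\theta^2,\qquad \theta\in\R/2\pi\mathbb Z,
\end{equation}
where $\sigma$ is a metric on a half-plane $\Sigma$ whose boundary $\Gamma$ is the axis of rotation. Let $K$ be the Gauss curvature of $\sigma$, let $d$ be the distance from $\Gamma$, and let $r$ be the distance from a base point on $\Gamma$.

\begin{definition}\label{def:G}
For $\alpha\in(0,\pi)$, the set $\G$ consists of the metrics \eqref{eq:warped} with bounded geometry and nonnegative sectional curvature such that $\int_\Sigma K\,dA=\pi-\alpha$ and, for every $N$,
\[
K+|\phi-\tanh d|\le C_N(1+r)^{-N}.
\]
\end{definition}

\begin{theorem}\label{thm:attract}
The Ricci flow starting at any $g_0\in\G$ is immortal and converges to $\W$.
\end{theorem}

This follows from a convergence principle in which symmetry plays no role.

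\begin{definition}\label{def:path}
An \emph{$\varepsilon$-path} is a piecewise linear path $(g_s)_{0\le s\le1}$ of metrics with $\sec_{g_s}\ge-\varepsilon$, such that $g_0$ has bounded geometry and each $g_s$ is uniformly equivalent to $g_0$, with bounded $g_0$-covariant derivatives of every order. Its \emph{length} is
\[
\int_0^1\int_M|\partial_sg_s|_{g_s}\,dV_{g_s}\,ds .
\]
A metric $g$ is \emph{at finite distance} from $\bar g$ if there is $\Lambda<\infty$ such that, for every $\varepsilon>0$, some $\varepsilon$-path of length at most $\Lambda$ has endpoints isometric to $\bar g$ and $g$.
\end{definition}

\begin{theorem}\label{thm:converge}
Let $(M^3,\bar g)$ be a steady gradient soliton with bounded geometry such that, for some $v>0$,
\begin{equation}\label{eq:growth}
\Vol B(x,r)\ge vr^2\qquad\text{for all }x\in M,\ r\ge1.
\end{equation}
If $g$ is at finite distance from $\bar g$, then the Ricci flow starting at $g$ is immortal and converges to $\bar g$.
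\end{theorem}

The hypotheses hold for the Bryant soliton, for $\R\times\text{Cigar}$ and for all flying wings. In particular, the Bryant soliton and the wings are stable under compactly supported perturbations, of any size, that can be reached through nonnegatively curved metrics. In the setting of \cite{DG} we get the following.

\begin{corollary}\label{cor:bryant}
Let $dr^2+\phi_B^2(r)\hat g$ be a Bryant soliton on $\R^3$, where $\hat g$ is the unit round metric on $S^2$. If $g=dr^2+\phi^2(r)\hat g$ has bounded geometry and nonnegative sectional curvature, and $\int_0^\infty|\phi^2-\phi_B^2|\,dr<\infty$, then the Ricci flow starting at $g$ is immortal and converges to that soliton.
\end{corollary}

The mechanism behind Theorem \ref{thm:converge} is that, in nonnegative curvature, the linearized Ricci flow does not increase the $L^1$-norm, and it dissipates this norm wherever the curvature is positive. The Ricci flow therefore shortens paths, which allows us to compare solutions that are far apart.

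Several ideas have precedents. Pointwise estimates for the linearized flow in dimension three go back to Anderson and Chow \cite{AC}. Integral estimates in which the curvature term is balanced against the decrease of the volume form appear in \cite{BCW} and \cite{DSS}. Deruelle \cite{deruelle} proved uniqueness of positively curved expanders by deforming along paths, and $L^1$-contraction is a classical tool for viscous shock waves \cite{FS}. In Section 4 we use Brendle's idea \cite{brendle} of correcting an approximate Killing field to a solution of $\Delta X+\nabla_{\nabla f}X=0$. Our starting point on the structure of wings is Lai's work, quoted as Theorem \ref{thm:lai}.

\subsection*{Outline.} Section 2 collects the quoted results and the $L^1$-estimate. In Section 3 we prove Theorem \ref{thm:converge} and Corollary \ref{cor:bryant}. In Section 4 we show that every flying wing of angle $\alpha$ belongs to $\G$ after scaling. In Section 5 we show that any two elements of $\G$ are at finite distance, and we deduce the remaining results.

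\section{Preliminaries}
All Ricci flows are complete, with bounded curvature on compact time intervals. They exist and are unique by \cite{shi} and \cite{chenzhu}. Our sign convention is that $R_{ijij}$ is a sectional curvature. We write $\kappa$ for the least sectional curvature at a point, $\kappa_\pm=\max\{\pm\kappa,0\}$, and $\|h\|$ for the $L^1$-norm of a tensor. We use the following two results.

\begin{theorem}[Simon \cite{simon}; Bamler, Cabezas-Rivas and Wilking \cite{BCW}]\label{thm:BCW}
Given $v_0>0$ there exist $\tau>0$ and $C\ge1$ with the following property. If $(M^3,g)$ is complete with bounded curvature, $\sec\ge-\varepsilon\ge-1$ and $\Vol B(x,1)\ge v_0$ for all $x$, then its Ricci flow exists on $[0,\tau]$ and satisfies $\sec\ge-C\varepsilon$ and $|\Rm|\le C/t$.
\end{theorem}

The cigar is the metric $d\rho^2+\tanh^2\!\rho\,d\theta^2$ on $\R^2$. Its potential is $2\log\cosh\rho$ and its scalar curvature is $4\sech^2\rho$.

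\begin{theorem}[Lai \cite{lai2}]\label{thm:lai}
A three-dimensional steady gradient soliton with positive sectional curvature is the Bryant soliton or a flying wing. A flying wing has the form \eqref{eq:warped}, and its potential has a critical point $p$. After scaling, the following hold.
\begin{itemize}
\item[(i)] If $x_i\to\infty$, then $(M,g,x_i)$ subconverges smoothly to $\R\times\mathrm{Cigar}$ or to a flat $\R^2\times S^1$. If $x_i\in\Gamma$, the limit is $\R\times\mathrm{Cigar}$, based at a tip of scalar curvature $4$.
\item[(ii)] For every $N$ we have $R\le C_N(1+d)^{-N}$.
\end{itemize}
\end{theorem}
We call a wing \emph{normalized} if it is scaled in this way. By (i) and Shi's estimates it has bounded geometry.

We also use the standard interpolation inequalities in the following form. Let $T$ be a tensor with bounded derivatives of every order on a manifold with bounded geometry, and let $m\ge1$ be a Lipschitz function. If $|T|m^N$ is bounded for every $N$, or integrable for every $N$, then $|\nabla^kT|m^N$ is bounded for all $k$ and $N$. This statement is local at unit scale.

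\subsection{Derived equations.}
The metric \eqref{eq:warped} is smooth if and only if $\sigma$ extends evenly and $\phi$ extends oddly to the double $S\cong\R^2$ of $\Sigma$, with $|\nabla\phi|=1$ on $\Gamma$. Indeed, in coordinates with $\Gamma=\{y=0\}$ we can then write $\sigma=a_1dx^2+2a_2y\,dx\,dy+a_3dy^2$ and $\phi=a_4y$, where the $a_i$ are even in $y$ and $a_3=a_4^2$ on $\Gamma$. Hence
\begin{equation}\label{eq:axis}
g=a_1dx^2+2a_2\,dx\,(y\,dy)+a_4^2(dy^2+y^2d\theta^2)+\frac{a_3-a_4^2}{y^2}(y\,dy)^2 .
\end{equation}
This also shows that, near the axis, bounds for the derivatives of $(\sigma,\phi)$ give bounds for the derivatives of $g$. The surface $S$ embeds totally geodesically in $(\R^3,g)$.

The eigenvalues of the curvature operator are $K$ and those of $-\nabla^2_\sigma\phi/\phi$. Thus
\begin{equation}\label{eq:sec}
\sec_g\ge-\varepsilon\quad\Longleftrightarrow\quad K\ge-\varepsilon\ \text{ and }\ \nabla_\sigma^2\phi\le\varepsilon\phi\,\sigma .
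\end{equation}
We identify invariant objects on $\R^3$ with objects on $\Sigma$. If $X$ is an invariant vector field tangent to $\Sigma$ and $e_\theta=\partial_\theta/\phi$, then
\begin{equation}\label{eq:horizontal}
\nabla_{e_\theta}X=X(\log\phi)\,e_\theta,\qquad
\Delta X=\Delta_\sigma X+\nabla_{\nabla\log\phi}X-X(\log\phi)\nabla\log\phi .
\end{equation}

On a steady soliton we put $\Delta_f=\Delta+\nabla_{\nabla f}$. We have $\Delta f=R$, the function $R+|\nabla f|^2$ is constant, $\Delta_f\nabla f=0$ and $\Div(e^f\Rm)=0$. Commuting derivatives and using the last identity gives
\begin{equation}\label{eq:gradX}
\Delta_fX=0\quad\Longrightarrow\quad\Delta_f\nabla_iX_j+2R_{ikjl}\nabla_kX_l=0 .
\end{equation}
If the soliton has the form \eqref{eq:warped} and $f$ is invariant, then
\[
\langle\nabla f,\nabla\log\phi\rangle=\Ric(e_\theta,e_\theta)=-\Delta\log\phi.
\]
Therefore
\begin{equation}\label{eq:u}
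u\doteq1-\phi^2\qquad\text{satisfies}\qquad\Delta_fu=-4|\nabla\phi|^2 .
\end{equation}

\subsection{Basic estimates.}
Up to diffeomorphisms, the linearization of the Ricci flow is the Lichnerowicz heat equation
\begin{equation}\label{eq:lich}
\partial_th_{ij}=\Delta_Lh_{ij}\doteq\Delta h_{ij}+2R_{ikjl}h_{kl}-R_{ik}h_{kj}-R_{jk}h_{ik}.
\end{equation}
Write $\Rm(h,h)=R_{ikjl}h_{ij}h_{kl}$. Let $h$ be symmetric with eigenvalues $h_i$, and let $K_{ij}$ be the sectional curvatures in an eigenbasis. Then
\[
R|h|^2-2\Rm(h,h)=2\sum_{i<j}K_{ij}\,(|h|^2-2h_ih_j).
\]
The coefficients $|h|^2-2h_ih_j$ are nonnegative. In dimension three their sum is $4|h|^2-(\tr h)^2$, which lies between $|h|^2$ and $4|h|^2$. Hence
\begin{equation}\label{eq:algebra}
2\Rm(h,h)\le(R-2\kappa_++8\kappa_-)|h|^2 .
\end{equation}

\begin{lemma}\label{lem:L1}
Let $g(t)$, $t\in[t_0,t_1]$, be a three-dimensional Ricci flow with bounded geometry. Let $h$ be a bounded symmetric solution of \eqref{eq:lich} with $\|h(t_0)\|<\infty$, and let $\psi\ge0$ be a bounded solution of $\partial_t\psi=-\Delta\psi$. Then, in the integrated sense,
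\begin{equation}\label{eq:L1}
\frac{d}{dt}\int|h|\psi\,dV\le\int(8\kappa_--2\kappa_+)|h|\psi\,dV .
\end{equation}
In particular, if $\sec\ge-\varepsilon$ and $8\varepsilon(t_1-t_0)\le\log2$, then
\begin{equation}\label{eq:dissipation}
\|h(t)\|\le2\|h(t_0)\|,\qquad\int_{t_0}^{t_1}\int\kappa_+|h|\,dV\,dt\le\|h(t_0)\| .
\end{equation}
\end{lemma}
\begin{proof}
We have $(\partial_t-\Delta)|h|^2=-2|\nabla h|^2+4\Rm(h,h)$. By Kato's inequality and \eqref{eq:algebra},
\[
(\partial_t-\Delta)|h|\le(R-2\kappa_++8\kappa_-)|h|
\]
weakly. Since the geometry is bounded, comparison with the heat kernel shows that $\|h(t)\|$ stays bounded, and we may integrate by parts using cutoff functions. The term $R|h|$ cancels against $\partial_tdV=-R\,dV$, which gives \eqref{eq:L1}. Taking $\psi=1$ gives \eqref{eq:dissipation}.
\end{proof}

\begin{lemma}\label{lem:gauge}
Let $g_s$ be an $\varepsilon$-path whose Ricci flows $g_s(t)$ exist on $[0,T]$ with uniformly bounded curvature. Let $h_s$ be the bounded solution of \eqref{eq:lich} along $g_s(t)$ with $h_s(0)=\partial_sg_s$. For each $t\in[0,T]$ there are diffeomorphisms $\Psi_s$, with $\Psi_0=\mathrm{id}$, such that
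\[
\partial_s\big(\Psi_s^*g_s(t)\big)=\Psi_s^*h_s(t).
\]
In particular $\Lip(g_1(t),g_0(t))\le\int_0^1\sup|h_s(t)|\,ds$.
\end{lemma}
\begin{proof}
We may work on one linear piece. For $s$ near a given $s_0$, consider the Ricci--DeTurck flow with background $g_{s_0}(t)$ and initial metric $g_s$. By the implicit function theorem in parabolic H\"older spaces, it exists on $[0,T]$ and depends smoothly on $s$. The same holds for the diffeomorphisms that convert it into a Ricci flow, and this Ricci flow is $g_s(t)$ by uniqueness. Thus $k=\partial_sg_s(t)$ exists and has bounded derivatives of every order. It solves
\[
\partial_tk=\Delta_Lk-\Lie_Zg,\qquad Z=\Div k-\tfrac12\nabla\tr k .
\]
Every time-dependent vector field $Y$ satisfies
\[
(\partial_t-\Delta_L)\Lie_Yg=\Lie_{\partial_tY-\Delta Y-\Ric(Y)}\,g.
\]
Let $Y_s$ be the bounded solution of $\partial_tY=\Delta Y+\Ric(Y)+Z$ with $Y(0)=0$. Then $k+\Lie_{Y_s}g$ solves \eqref{eq:lich}, so it equals $h_s$. We take for $\Psi_s$ the flow, in the variable $s$, of the bounded vector fields $Y_s(t)$.
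\end{proof}

\begin{remark}\label{rem:polygon}
Suppose that a path satisfies Definition \ref{def:path}, except that it is only Lipschitz in $s$ with respect to each uniform $C^k$-norm. Then a sufficiently fine inscribed polygon is a $2\varepsilon$-path of at most twice the length.
\end{remark}

\section{Analysis of Ricci flow at finite distance from a soliton}
\subsection{Volume growth along a path.}
We first show that a path of bounded length cannot collapse. Since lengths do not grow under the flow, this will give curvature bounds that are uniform in time.

\begin{lemma}\label{lem:volume}
Given $v,\Lambda>0$ there exist $v'>0$ and $r_0\ge1$ with the following property. Let $(\gamma_s)_{0\le s\le1}$ be a piecewise smooth path of complete metrics on $M^3$ of length at most $\Lambda$, with $|\partial_s\gamma_s|$ bounded. Assume that $\gamma_0$ satisfies \eqref{eq:growth} and that $\Ric_{\gamma_s}\ge-r_1^{-2}$ for some $r_1\ge r_0$. Then
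\[
\Vol_{\gamma_s}B_{\gamma_s}(x,r)\ge v'r^2\qquad\text{for all $s$, all $x$, and }1\le r\le r_1 .
\]
\end{lemma}
\begin{proof}
In this proof $C$ and $C_1\ge1$ are universal constants, and $d_s$ is the distance function of $\gamma_s$. Fix $r\in[r_0,r_1]$. Choose $\psi:[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,r]$, $\psi=0$ on $[2r,\infty)$ and $|\psi'|\le2/r$. For a bounded set $A$ put
\[
I(s)=\int_A\int_M\psi(d_s(y,y'))\,dV_s(y')\,dV_s(y).
\]
Balls of radius $2r$ have volume at most $Cr^3$. So the variation of the two measures contributes at most $Cr^3\|\partial_s\gamma_s\|$ to $|I'|$. Moreover, $|\partial_sd_s(y,y')|$ is bounded by the integral of $|\partial_s\gamma_s|$ over a minimizing geodesic $\overline{yy'}$. The segment inequality \cite[Theorem 2.11]{CC}, applied on a cover by balls of radius comparable to $r$ with bounded overlap, gives
\[
\iint_{\{d_s\le2r\}}\Big(\int_{\overline{yy'}}|\partial_s\gamma_s|\Big)\,dV_s\,dV_s\le Cr^4\|\partial_s\gamma_s\| .
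\]
Hence $|I'(s)|\le Cr^3\|\partial_s\gamma_s\|$. We also have $|\frac{d}{ds}\Vol_sA|\le\|\partial_s\gamma_s\|$.

Now fix $s$ and $x$, and take $A=B_{\gamma_s}(x,r)$. Write $\Vol_sA=ar^2$. Then $I(0)\ge(ar^2-\Lambda)vr^2$. By Bishop--Gromov, $I(s)\le ar^2\Vol_sB_{\gamma_s}(x,3r)\le C_1a^2r^4$. Therefore
\[
C_1a^2\ge va-\frac{v\Lambda}{r^2}-\frac{C\Lambda}{r}.
\]
If $r_0=r_0(v,\Lambda)$ is large, this inequality fails for $a=v/(2C_1)$. But $a$ depends continuously on $s$ and is at least $v$ at $s=0$. So $a>v/(2C_1)$ for all $s$. The radii $1\le r\le r_0$ are covered by Bishop--Gromov.
\end{proof}

\subsection{Decay of the linearized flow.}
A solution of \eqref{eq:lich} loses mass where the curvature is positive, and it spreads out where the flow splits. The next lemma combines the two effects.

\begin{lemma}\label{lem:decay}
Given $v,C_0,\eta>0$ there is an integer $j\ge12$ with the following property. Let $g(t)$, $t\in[-j,0]$, be a three-dimensional Ricci flow with $|\Rm|\le C_0$ and $\sec\ge-j^{-2}$, such that $\Vol_{g(t)}B_{g(t)}(x,r)\ge vr^2$ for all $x$, all $t$ and $1\le r\le j$. Then every bounded symmetric solution of \eqref{eq:lich} satisfies
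\[
\sup_M|h(0)|\le\eta\,\|h(-j)\|+j\int_{-j}^0\int\kappa_+|h|\,dV\,dt .
\]
\end{lemma}
\begin{proof}
Otherwise there is a counterexample $(g_j,h_j)$ for every $j$, and we may normalize it by $\|h_j(-j)\|=1$. By Lemma \ref{lem:L1} we have $\|h_j(t)\|\le2$. Local parabolic estimates then bound $h_j$ and its derivatives uniformly on $[-j+1,0]$. It follows that $\iint\kappa_+|h_j|\le C/j$, and that $|h_j|(x_j,0)\ge\eta$ at some point $x_j$.

By Hamilton's compactness theorem, a subsequence based at $x_j$ converges to an ancient flow $(M,g(t),x_0)$ with bounded nonnegative curvature that satisfies \eqref{eq:growth}. The tensors $h_j$ converge to a bounded solution $h$ of \eqref{eq:lich} with
\[
\|h(t)\|\le2,\qquad\kappa|h|\equiv0,\qquad h(x_0,0)\ne0 .
\]
In particular $\kappa(x_0,0)=0$. By the strong maximum principle \cite{four}, either the flow is flat, or its universal cover is $\R\times(N^2,g_N(t))$ with $N$ positively curved.

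In the flat case $|h|$ is a subsolution of the heat equation. The Li--Yau bound for the heat kernel gives $|h|(x_0,0)\le C/\Vol B(x_0,\sqrt T)$ for every $T>0$. This contradicts \eqref{eq:growth}.

In the second case the deck group preserves the splitting, and the isometry group of $N$ is compact. If the deck group were infinite, it would act cocompactly on $\R$, and the volume growth of $M$ would be at most that of $N$. A non-flat ancient solution with bounded nonnegative curvature has asymptotic volume ratio zero \cite[11.4]{perelman}, so this would contradict \eqref{eq:growth}. Hence the deck group is finite. After lifting we may assume that $M=\R\times N$, with $\|h(t)\|$ still bounded.

Let $\psi_0\ge0$ be a smooth compactly supported function on $\R$, and let $\psi(\cdot,t)$ be its evolution by the heat equation on $\R$ for time $|t|$. As a function on $M$ it solves $\partial_t\psi=-\Delta\psi$, and $\psi(\cdot,-T)\le CT^{-1/2}$. By \eqref{eq:L1},
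\[
\int|h(0)|\psi_0\,dV\le CT^{-1/2}\|h(-T)\|\longrightarrow0\qquad\text{as }T\to\infty .
\]
Thus $h(0)=0$, which is a contradiction.
\end{proof}

\subsection{Convergence to the soliton.}
\begin{proof}[Proof of Theorem \ref{thm:converge}]
Let $\Lambda$ be as in Definition \ref{def:path}. Let $v'$ be given by Lemma \ref{lem:volume} for $v$ and $2\Lambda$, and let $\tau$ and $C$ be given by Theorem \ref{thm:BCW} for $v_0=v'$. Fix $\eta>0$, and let $j$ be given by Lemma \ref{lem:decay} for $v'$, $C/\tau$ and $\eta$. Fix $T=m\tau>\tau+j$, with $m$ an integer. Finally, choose an $\varepsilon$-path $g_s$ from $\bar g$ to $g$ of length at most $\Lambda$, with $\varepsilon$ so small that $\varepsilon'\doteq C^m\varepsilon$ satisfies
\[
8\varepsilon'T\le\log2,\qquad2\varepsilon'\le\max\{r_0,j\}^{-2}.
\]
\begin{claim}\label{claim:exist}
The flows $g_s(t)$ exist on $[0,T]$. They satisfy $\sec\ge-\varepsilon'$ and $\Vol B(x,r)\ge v'r^2$ for $1\le r\le j$. Moreover $|\Rm|\le C/\tau$ for $t\ge\tau$.
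\end{claim}
\begin{proof}[Proof of Claim \ref{claim:exist}]
Suppose that the flows exist on $[0,k\tau]$, where $0\le k\le m$, with uniformly bounded curvature and $\sec\ge-C^k\varepsilon$. This holds for $k=0$. For $t\le k\tau$, the path $\Psi_s^*g_s(t)$ of Lemma \ref{lem:gauge} has length $\int_0^1\|h_s(t)\|\,ds\le2\Lambda$, by \eqref{eq:dissipation}. It starts at $g_0(t)$, which is isometric to $\bar g$. So Lemma \ref{lem:volume} gives the volume bound at time $t$. If $k<m$, Theorem \ref{thm:BCW} extends the flows to time $(k+1)\tau$ with $\sec\ge-C^{k+1}\varepsilon$. This completes the induction. The curvature bound at time $t$ follows from Theorem \ref{thm:BCW} applied at time $t-\tau$.
\end{proof}
Since $T$ can be arbitrarily large, the flow $g(t)$ starting at $g$ is immortal, and $|\Rm|\le C/\tau$ for $t\ge\tau$. In particular $\ell(t)\doteq\Lip(g(t),\bar g)$ is a Lipschitz function on $[\tau,\infty)$. For $t\in[\tau+j,T]$, Lemmas \ref{lem:gauge} and \ref{lem:decay} give
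\[
\ell(t)\le\int_0^1\sup|h_s(t)|\,ds\le2\Lambda\eta+j\int_0^1\int_{t-j}^t\int\kappa_+|h_s|\,dV\,dt'\,ds .
\]
We integrate in $t$ and use \eqref{eq:dissipation} to find
\[
\int_{\tau+j}^T\big(\ell(t)-2\Lambda\eta\big)_+\,dt\le j^2\Lambda .
\]
The right-hand side does not depend on $T$, and the function $\ell$ does not depend on the chosen path. As $\ell$ is Lipschitz, we conclude that $\limsup_{t\to\infty}\ell(t)\le2\Lambda\eta$. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bryant}]
The profile $\phi_B$ grows like $\sqrt r$, so the Bryant soliton satisfies \eqref{eq:growth}. Both profiles are concave with slope in $[0,1]$. The same then holds for $\phi_s=(1-s)\phi_B+s\phi$, so $dr^2+\phi_s^2\hat g$ has nonnegative curvature. The integral condition and the slope bound give $\phi-\phi_B\to0$ at infinity, so these metrics are uniformly equivalent. The bounds on their derivatives follow from the bounds on the derivatives of the radial curvatures $-\phi''/\phi$ and $-\phi_B''/\phi_B$. The length of the path is at most $C\int|\phi^2-\phi_B^2|\,dr$. We conclude by Remark \ref{rem:polygon} and Theorem \ref{thm:converge}.
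\end{proof}

\section{Asymptotics of flying wings}
Throughout this section $(M,g,f)$ is a normalized flying wing of angle $\alpha$. Theorem \ref{thm:lai} gives no rate for the convergence to $\R\times\text{Cigar}$ along the edges, and a rate is needed to construct paths of finite length. We prove the following.

\begin{proposition}\label{prop:wing}
The metric $g$ belongs to $\G$ and satisfies \eqref{eq:growth}.
\end{proposition}

The potential $f$ is strictly convex and unique up to a constant. Hence it is $O(2)$-invariant, and its minimum point $p$ lies on $\Gamma$. We measure $r$ from $p$; then $f$ is comparable to $r$ at infinity. The point $p$ divides $\Gamma$ into two edges $\Gamma_\pm$. Along each of them $|\nabla f|$ increases and $R\to4$. So there is $c>0$ with
\[
R+|\nabla f|^2=c^2+4 .
\]
In the limits along either edge, the Killing field $\partial_\theta$ converges to the rotation of the cigar. If $\xi$ denotes the outward coordinate on the factor $\R$, we therefore have, up to additive constants in $f$,
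\begin{equation}\label{eq:limits}
d\to\rho,\qquad\phi\to\tanh\rho,\qquad f\to c\,\xi+2\log\cosh\rho .
\end{equation}
The function $f$ is Lipschitz on $M$ and grows at a definite rate along the ends of $\Gamma$. Hence
\begin{equation}\label{eq:length}
\operatorname{length}\big(\Gamma\cap B(x,L)\big)\le CL\qquad\text{for all }x\in M,\ L\ge1 .
\end{equation}
We write $O(m^{-\infty})$ for a quantity bounded by $C_N(1+m)^{-N}$ for every $N$.

\subsection{The region away from the edges.}
By positivity of the curvature and \eqref{eq:limits}, there is $c_0>0$ such that $\Ric(\partial_\rho,\partial_\rho)\ge c_0$ on the first unit of length of every minimizing geodesic leaving $\Gamma$. Here $\partial_\rho$ denotes its unit tangent. Since $\partial_\rho f=0$ on $\Gamma$ and $f$ is convex, we get $\partial_\rho f\ge c_0\min\{d,1\}$. Let $\Phi_t$ be the flow of $\nabla f$. By the first variation formula,
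\begin{equation}\label{eq:escape}
\frac{d}{dt}\,d(\Phi_t(x))\ge c_0\min\{d(\Phi_t(x)),1\}.
\end{equation}

\begin{lemma}\label{lem:u}
The function $u=1-\phi^2$ is positive, and $\nabla^ku=O(d^{-\infty})$ for every $k\ge0$. Moreover, $|\nabla\phi|$ has a positive lower bound on $\{\phi\le1/2\}$.
\end{lemma}
\begin{proof}
Off the axis, the derivative of $\log\phi$ along $\nabla f$ is $\Ric(e_\theta,e_\theta)\in(0,R]$. By \eqref{eq:escape} and Theorem \ref{thm:lai}(ii), the limit $F(x)=\lim_{t\to\infty}\log\phi(\Phi_t(x))$ exists, and
\[
0<F-\log\phi\le C_Nd^{-N}\qquad\text{where }d\ge1 .
\]
For the same reasons, $\int_0^\infty R\circ\Phi_t\,dt$ is bounded on each compact curve in the interior of $\Sigma$. So the images of such a curve under $\Phi_t$ have bounded length, while $d\to\infty$ on them. Since $\phi$ is concave and positive, we have $|\nabla\log\phi|\le1/d$. It follows that $F$ is constant. Evaluating at points at distance $D$ from $\Gamma$ that tend to infinity, we get $|F-\log\tanh D|\le C_ND^{-N}$ by \eqref{eq:limits}. Thus $F=0$, and $0<u=O(d^{-\infty})$.

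The Killing field $\partial_\theta$ is bounded, so $\phi^2$ has bounded derivatives of every order. Interpolation gives the decay of $\nabla^ku$. Finally, $\{\phi\le1/2\}$ lies within bounded distance of $\Gamma$ and $\nabla\phi$ never vanishes, so the last assertion follows from \eqref{eq:limits}.
\end{proof}

Fix $x_0$ in the interior of $\Sigma$. The trajectory $t\mapsto\Phi_t(x_0)$ runs from $p$ to infinity. It divides $\Sigma$ into two closed regions $\Sigma_\pm\supset\Gamma_\pm$. By \eqref{eq:escape} and the bound on $|\nabla f|$,
\begin{equation}\label{eq:middle}
d\ge C^{-1}r-C\qquad\text{on }\Sigma_+\cap\Sigma_- .
\end{equation}
In particular, points of $\Sigma_+$ that tend to infinity with $d$ bounded stay within bounded distance of $\Gamma_+$. We treat $\Sigma_+$; the argument for $\Sigma_-$ is the same.

\subsection{An almost parallel vector field along an edge.}
\begin{lemma}\label{lem:X}
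There is an invariant vector field $X$, tangent to $\Sigma$ and with bounded derivatives of every order, such that:
\begin{itemize}
\item[(i)] $\Delta_fX=0$ and $\nabla X=O(d^{-\infty})$;
\item[(ii)] $|X|\to1$ and $X(f)\to c$ as $d\to\infty$;
\item[(iii)] $X$ converges smoothly to $\partial_\xi$ in the limits along $\Gamma_+$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $J$ be the rotation by $\pi/2$ on $\Sigma$, oriented so that $J\partial_\xi=\partial_\rho$ along $\Gamma_+$. Let $\chi$ be a cutoff function that vanishes on $[0,1/4]$ and equals $1$ on $[1/2,1]$. Put
\[
\tilde X=\chi(\phi)\,\frac{c\,\nabla f-2J\nabla f}{c^2+4}.
\]
This field satisfies (ii), and $\nabla\tilde X=O(d^{-\infty})$ by \eqref{eq:horizontal} and Lemma \ref{lem:u}. In the limits along $\Gamma_+$ we have $\nabla f=c\,\partial_\xi+2\tanh\rho\,\partial_\rho$, so that $|\tilde X-\partial_\xi|\le C\sech^2\rho$ there.

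In the second formula of \eqref{eq:horizontal}, only the last term fails to commute with $J$. Since $\Delta_f\nabla f=0$, it follows that $|\Delta_f(J\nabla f)|\le2|\nabla f||\nabla\log\phi|^2$. On $\{\phi\le1/2\}$ we use instead the lower bound for $|\nabla\phi|$. By \eqref{eq:u} there is thus a constant $A$ with
\[
|\Delta_f\tilde X|\le4A|\nabla\phi|^2=-A\Delta_fu\qquad\text{on }M .
\]
Exhaust $M$ by invariant smooth domains, and on each of them solve $\Delta_fY=-\Delta_f\tilde X$ with zero boundary values. The solution is unique, hence $O(2)$-invariant, hence tangent to $\Sigma$. By Kato's inequality $\Delta_f(|Y|-Au)\ge0$, so $|Y|\le Au$. A subsequence of these solutions converges to a field $Y$ on $M$ with the same bound, and we put $X=\tilde X+Y$. Elliptic estimates bound all derivatives of $X$. Interpolation gives $\nabla Y=O(d^{-\infty})$, which proves (i) and (ii).

In any subsequential limit along $\Gamma_+$, the field $Z=X-\partial_\xi$ satisfies $\Delta_fZ=0$ and $|Z|\le C\sech^2\rho$. After translating in $\xi$ and passing to a further limit, we may assume that the supremum of the subsolution $|Z|^2$ is attained. By the strong maximum principle $|Z|$ is then constant, so it is zero. This proves (iii).
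\end{proof}

We now improve the decay of $\nabla X$ along $\Gamma_+$, for which we have no rate so far, to decay faster than every power. The tool is a stationary version of Lemma \ref{lem:L1}.

\begin{lemma}\label{lem:rapid}
On $\Sigma_+$ we have $\nabla^kX=O(r^{-\infty})$ for every $k\ge1$.
\end{lemma}
\begin{proof}
Let $w=|\nabla X|$. The inequality $2\Rm(T,T)\le R|T|^2$ holds for symmetric $T$ by \eqref{eq:algebra}. It also holds for antisymmetric $T$, since in dimension three $\Rm(T,T)/|T|^2$ is then a sectional curvature. Mixed terms vanish. Hence \eqref{eq:gradX} gives $\Delta_fw+Rw\ge0$ weakly. As $\Delta f=R$, this says that
\begin{equation}\label{eq:flux}
\int w\,P\psi\,dV\ge0,\qquad P\doteq\Delta-\nabla_{\nabla f},
\end{equation}
for all smooth compactly supported $\psi\ge0$.

\begin{claim}\label{claim:b}
There is a smooth function $b\ge1$, with $b-f$ and $|\nabla b|$ bounded and $|Pb|\le C$, such that $Pb\le-c^2/2$ outside a compact set.
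\end{claim}
\begin{proof}[Proof of Claim \ref{claim:b}]
Take $b=f+\log(u+\delta)+\text{const}$, with $\delta=c^2/16$. As $d\to\infty$ we have $Pb\to-c^2-4$. By \eqref{eq:limits} it remains to compute on $\R\times\text{Cigar}$. There
\[
Pf=4u-c^2-4\phi^2,\qquad Pu=-4u^2+8\phi^2u,\qquad|\nabla u|^2=4\phi^2u^2 .
\]
With $q=u/(u+\delta)$ we obtain
\[
Pb=-c^2+4u(1-q)-4\phi^2(1-q)^2\le-c^2+4\delta=-\tfrac34c^2 .\qedhere
\]
\end{proof}

Let $\chi:M\to[0,1]$ be a smooth function with bounded derivatives that equals $1$ on the orbits through $\Sigma_+$ and vanishes at distance at least $1$ from them. By \eqref{eq:middle} and Lemma \ref{lem:X}(i), we have $w=O(r^{-\infty})$ on the unit neighbourhood of the support of $\nabla\chi$. We also have
\begin{equation}\label{eq:sublinear}
\int_{\{b\le L\}}\chi w\,dV=o(L)\qquad\text{as }L\to\infty .
\end{equation}
Indeed, $K>0$ and $\phi<1$, so \eqref{eq:length} shows that each set $\{b\le L,\ i\le d\le i+1\}$ has volume at most $CL$. The part of the integral where $d\ge D$ is therefore at most $CL/D$. For fixed $D$, the part where $d\le D$ is $o(L)$, because $w\to0$ there by Lemma \ref{lem:X}(iii).

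Let $\zeta$ be a nonincreasing cutoff function that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Fix $N$, and for $m\ge1$ put
\[
F_m(b)=\int_0^bt^N\zeta(t/m)\,dt .
\]
Then $F_m''\le NF_m'/b$. So, outside a compact set that does not depend on $m$,
\[
P\big(F_m(b)\big)=F_m'\,Pb+F_m''\,|\nabla b|^2\le-\frac{c^2}{4}F_m'(b).
\]
We apply \eqref{eq:flux} to $\psi=\chi F_m(b)\zeta(b/L)$, with $L>2m$. The terms containing derivatives of $\chi$ are bounded independently of $m$ and $L$, since $F_m+F_m'\le2b^{N+1}$. Where $\zeta(b/L)$ is not locally constant, $F_m(b)$ is constant and $|P\zeta(b/L)|\le C/L$. Hence
\[
\frac{c^2}{4}\int\chi w\,F_m'(b)\,dV\le C_N+\frac{C_{N,m}}{L}\int_{\{b\le2L\}}\chi w\,dV .
\]
Let $L\to\infty$, using \eqref{eq:sublinear}, and then let $m\to\infty$. We find that $\int\chi w\,b^N\,dV<\infty$ for every $N$. The lemma follows by interpolation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wing}]
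By Lemma \ref{lem:X}, we have $|X|\ge1/2$ and $X(f)\ge c/2$ on $\Sigma_+$ outside a compact set. The Ricci identity gives $K|X|\le2|\nabla^2X|$. So $K=O(r^{-\infty})$ on $\Sigma_+$ by Lemma \ref{lem:rapid}.

We next show that $\phi-\tanh d=O(r^{-\infty})$ at $x\in\Sigma_+$. If $d(x)\ge\sqrt{r(x)}$, this follows from Lemma \ref{lem:u}. Suppose that $d(x)\le\sqrt{r(x)}$, with $r(x)$ large. Follow the trajectory $x(t)$ of $X$ from $x$ for as long as $d\le2\sqrt{r(x)}$. Since $X(f)\ge c/2$, we have $r(x(t))\ge C^{-1}(r(x)+t)$. By \eqref{eq:middle}, the trajectory and the minimizing geodesics joining it to $\Gamma$ stay in $\Sigma_+$.

By \eqref{eq:horizontal} we have $|X(\phi)|\le|\nabla X|$. Since $X$ is tangent to $\Gamma$, the quantity $|\langle X,\partial_\rho\rangle|$ at the end of a minimizing geodesic from $\Gamma$ is at most the integral of $|\nabla X|$ along that geodesic. By Lemma \ref{lem:rapid}, the total variations of $\phi$ and of $d$ along the trajectory are therefore $O(r(x)^{-\infty})$. In particular the trajectory stays in the region for all $t\ge0$, and $d$ is bounded on it. By \eqref{eq:limits}, $\phi-\tanh d$ tends to zero along it. This proves the estimate at $x$.

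Since $\phi<1$, the manifold $M$ and the surface $\Sigma$ have the same asymptotic cone. So the double $S$ is asymptotic to a cone of angle $2\alpha$, and $\int_\Sigma K\,dA=\pi-\alpha$. Thus $g\in\G$.

Finally, by Bishop--Gromov on $S$, every ball of radius $L$ in $\Sigma$ has area at least $\alpha L^2/2$. By \eqref{eq:length}, the part of such a ball where $d\le1$ has area at most $CL$, and $\phi$ has a positive lower bound on the rest. As all orbits have length less than $2\pi$, this gives \eqref{eq:growth} for large radii. For bounded radii it follows from bounded geometry.
\end{proof}

\section{Ricci flow with $O(2)$-symmetry}
\subsection{Paths of finite length.}
By \eqref{eq:sec}, nonnegative curvature is a convex condition on $\phi$ when $\sigma$ is fixed. It is also a convex condition on the logarithm of the conformal factor of $\sigma$. We use these two facts in turn.

\begin{proposition}\label{prop:path}
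Any two metrics in $\G$ are at finite distance from each other.
\end{proposition}
\begin{proof}
Let the two metrics be given by $(\sigma_0,\phi_0)$ and $(\sigma_1,\phi_1)$. Their doubled bases have bounded geometry and total curvature $2\pi\beta$, where $\beta=1-\alpha/\pi\in(0,1)$. The functions $\phi_i$ are bounded, and so have bounded derivatives of every order.

\begin{claim}\label{claim:base}
Up to isometry, $\sigma_0$ and $\sigma_1$ are the endpoints of a smooth path $\sigma_s$ of complete even metrics on $S$ with $K\ge0$. These metrics are uniformly equivalent, all derivatives of $\sigma_s$ and $\partial_s\sigma_s$ are uniformly bounded, and $|\partial_s\sigma_s|\le C(1+r)^{-4}$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:base}]
Consider one of the two metrics. By uniformization we may write it as $e^{2\omega}|dz|^2$ on $\C$, in such a way that the reflection is $z\mapsto\bar z$ and $\Sigma$ is the upper half-plane. Let $\mu=K\,dA$. For a complete metric on $\C$ with integrable curvature, Huber's theorem \cite{huber} states that
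\[
\omega(z)=\text{const}-\frac1{2\pi}\int\log\frac{|z-y|}{|y|}\,d\mu(y).
\]
Since $|z-y|/|y|\le(1+|z|)\max\{1,1/|y|\}$, we get $\omega\ge-\beta\log(1+|z|)-C$. Hence $r\ge C^{-1}|z|^{1-\beta}-C$. So $K=O(|z|^{-\infty})$, and all moments of $\mu$ are finite. It follows that
\[
\omega(z)\le C+\frac1{2\pi}\int_{|z-y|<1}\log\frac1{|z-y|}\,d\mu(y).
\]
Far from the origin, discs of radius $3$ have $\mu$-measure less than $1$. Jensen's inequality then bounds the integral of $e^{4\omega}$ over the concentric discs of radius $2$. So the density $Ke^{2\omega}$ of $\mu$ is uniformly locally in $L^2$, and the last display gives $\omega\le C$. Thus this density is $O(|z|^{-\infty})$. By elliptic bootstrapping and bounded geometry, its Euclidean derivatives are bounded. By interpolation it is a Schwartz function.

Expanding the logarithm, we obtain an asymptotic expansion
\[
\omega=c_0-\beta\log|z|+\operatorname{Re}\sum_{k=1}^3c_kz^{-k}+O(|z|^{-4}),
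\]
which may be differentiated any number of times. The coefficients are real by symmetry. Since $\beta\ne1$, we can arrange that $c_0=0$ by scaling $z$.

Let $\omega_0$ and $\omega_1$ be the two conformal factors obtained in this way, and put $\omega_s=(1-s)\omega_0+s\omega_1$. Then $\omega_s$ is superharmonic and has an expansion of the same form, with coefficients $c_k(s)$. We remove these coefficients by a change of coordinates. Define $e_k(s)$ by
\[
\exp\Big(\sum_{k=1}^3c_k(s)z^{-k}\Big)=1+\sum_{k=1}^3e_k(s)z^{-k}+O(|z|^{-4}).
\]
For large $|z|$ put
\[
\zeta_s(z)=z\Big(1+\sum_{k=1}^3\frac{(1-\beta)\,e_k(s)}{1-\beta-k}\,z^{-k}\Big)^{1/(1-\beta)}.
\]
The denominators do not vanish, because $0<\beta<1$. Differentiating $\zeta_s^{1-\beta}$ gives
\[
|\zeta_s|^{-2\beta}|\zeta_s'|^2=|z|^{-2\beta}\Big|1+\sum_{k=1}^3e_k(s)z^{-k}\Big|^2=e^{2\omega_s}\big(1+O(|z|^{-4})\big).
\]
The function $\zeta_s-z$ is bounded and holomorphic near infinity. Cutting it off on a large annulus, we extend $\zeta_s$ to a diffeomorphism of $\C$ that commutes with conjugation and depends smoothly on $s$. Let $\sigma_s$ be the push-forward of $e^{2\omega_s}|dz|^2$ by this diffeomorphism. Then
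\[
\sigma_s=\big(1+O(|z|^{-4})\big)|z|^{-2\beta}|dz|^2
\]
near infinity, and this expansion may be differentiated in $z$ and in $s$. Since $r\le C|z|$ there, the claim follows.
\end{proof}

Let $d_s$ be the $\sigma_s$-distance from $\Gamma$. It is concave on $(\Sigma,\sigma_s)$ by \cite[Theorem 1.10]{CG}, and hence so is $\tanh d_s$. We join the two pairs in three stages:
\[
(\sigma_0,\phi_0)\ \longrightarrow\ (\sigma_0,\tanh d_0)\ \longrightarrow\ (\sigma_1,\tanh d_1)\ \longrightarrow\ (\sigma_1,\phi_1).
\]
In the first and last stage we interpolate the warping functions linearly. In the middle stage we use $(\sigma_s,\tanh d_s)$. There, $|\partial_sd_s|$ is at most the integral of $|\partial_s\sigma_s|$ along a minimizing geodesic to $\Gamma$. This is at most $Cd_s(1+r)^{-4}$ where $d_s\le r/C$, and at most $Cd_s$ everywhere. Hence $|\partial_s\tanh d_s|\le C(1+r)^{-4}$.

We reparametrize the whole path by $s\in[0,1]$ and denote it by $(\sigma_s,\phi_s)$. Each $\phi_s$ is concave and uniformly Lipschitz on $(\Sigma,\sigma_s)$, and $\phi_s\ge C^{-1}\min\{d_0,1\}$. By Definition \ref{def:G} and the estimate just proved,
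\begin{equation}\label{eq:speed}
|\partial_s\sigma_s|+|\partial_s\phi_s|\le C(1+r)^{-4}.
\end{equation}
The distance of a point from $\Gamma$ is half its distance from its mirror image. So bounded geometry provides $\iota>0$ such that the signed distance functions are smooth on the collar $\{d_0<4\iota\}$. On this collar $\phi_s$ is smooth and odd, $|\nabla\phi_s|=1$ on $\Gamma$, and all derivatives of $\phi_s$ and $\partial_s\phi_s$ are uniformly bounded.

It remains to smooth $\phi_s$ away from the axis. For small $\lambda>0$, let $\psi_\lambda$ denote the Riemannian convolution \cite{GW} of a function $\psi$ at radius $\lambda$, always taken with respect to $\sigma_0$. Locally, $\psi_\lambda$ is an average of the functions $\psi\circ E_a$, where
\[
E_a(x)=\exp_x\big(a^1e_1(x)+a^2e_2(x)\big),\qquad|a|\le\lambda,
\]
and $e_1,e_2$ is an orthonormal frame. The maps $E_a$ are $C\lambda$-close to the identity in $C^2$. They therefore send unit-speed $\sigma_s$-geodesics to curves with acceleration at most $C\lambda$. Since $\phi_s$ is concave and Lipschitz, it follows that $\nabla^2_{\sigma_s}(\phi_s)_\lambda\le C\lambda\,\sigma_s$ on $\{d_0\ge\iota\}$.

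Let $\chi$ be a smooth function of $d_0$ that vanishes for $d_0\le\iota$ and equals $1$ for $d_0\ge2\iota$. Put $\mathcal S\psi=\psi+\chi(\psi_\lambda-\psi)$ and
\[
\hat\phi_s=\mathcal S\phi_s+(\mathrm{id}-\mathcal S)\big((1-s)\phi_0+s\phi_1\big).
\]
Then $\hat\phi_0=\phi_0$ and $\hat\phi_1=\phi_1$, and $\hat\phi_s=\phi_s$ on $\{d_0\le\iota\}$. The second summand is $O(\lambda)$ in $C^2$. So is $\mathcal S\phi_s-\phi_s$ on $\{\iota\le d_0\le2\iota\}$. Hence $\nabla^2_{\sigma_s}\hat\phi_s\le C\lambda\hat\phi_s\sigma_s$ everywhere. By \eqref{eq:sec}, the metrics
\[
g_s=\sigma_s+\hat\phi_s^2\,d\theta^2
\]
have $\sec\ge-C\lambda$. By \eqref{eq:axis} they form a path that is Lipschitz in each uniform $C^k$-norm.

Estimate \eqref{eq:speed} implies $|\phi_1-\phi_0|\le C(1+r)^{-4}$. So it also holds for $\hat\phi_s$, with a constant independent of $\lambda$. Since $dV=\hat\phi_s\,dA\,d\theta$,
\[
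\|\partial_sg_s\|\le C\int_\Sigma\big(|\partial_s\sigma_s|+|\partial_s\hat\phi_s|\big)\,dA\le C\int_\Sigma(1+r)^{-4}\,dA<\infty,
\]
uniformly in $s$ and $\lambda$. As $\lambda$ is arbitrarily small, Remark \ref{rem:polygon} completes the proof.
\end{proof}

\subsection{Classification of steady solitons.}
\begin{proof}[Proof of Theorems \ref{thm:unique} and \ref{thm:attract}]
Let $\bar g$ be any normalized flying wing of angle $\alpha$; one exists by \cite{lai3}. By Proposition \ref{prop:wing}, it lies in $\G$ and satisfies \eqref{eq:growth}. By Proposition \ref{prop:path} and Theorem \ref{thm:converge}, the Ricci flow starting at any $g_0\in\G$ is immortal and converges to $\bar g$. This is Theorem \ref{thm:attract}.

Now let $g_0$ be a second normalized wing of angle $\alpha$. It lies in $\G$ by Proposition \ref{prop:wing}, and every time-slice of its Ricci flow is isometric to $g_0$. Hence $\Lip(g_0,\bar g)=0$. So there are diffeomorphisms $\Psi_i$, from the first wing to the second, whose bi-Lipschitz constants tend to $1$.

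Suppose that $\Psi_i(p)$ tended to infinity along a subsequence. Then $(\R^3,\bar g,p)$ would be a pointed Gromov--Hausdorff limit of the second wing at infinity. By Theorem \ref{thm:lai}(i) it would be isometric to $\R\times\text{Cigar}$ or to $\R^2\times S^1$, which is impossible because $\bar g$ has positive curvature. Thus $\Psi_i(p)$ stays bounded. By Arzel\`a--Ascoli, a subsequence of the $\Psi_i$ converges to an isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
The sectional curvature is nonnegative by \cite{chen}. If it is not positive, the strong maximum principle \cite{four} shows that the universal cover is the product of a line and a two-dimensional steady soliton. The latter is flat or the cigar \cite{formation}. If the curvature is positive, we apply Theorem \ref{thm:lai} and Theorem \ref{thm:unique}. Wings of different angles are not homothetic, since their asymptotic cones differ. Finally, the wings constructed in \cite{lai3} are $\mathbb Z_2\times O(2)$-symmetric and realize every angle, so by Theorem \ref{thm:unique} every wing has this symmetry.
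\end{proof}

\end{document}
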